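\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}

\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{rem}{Remark}
\newtheorem{defn}{Definition}
\newtheorem{prob}{Problem}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\fh}{{\mathfrak h}}
\newcommand{\fn}{{\mathfrak n}}
\newcommand{\tX}{\widetilde X}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Fut}{\mathrm{Fut}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\newcommand{\ddb}{\sqrt{-1}\,\partial\bar\partial}

\begin{document}

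\title[Extremal K\"ahler metrics and split tangent bundles]{Extremal K\"ahler metrics on manifolds with split tangent bundle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a compact K\"ahler manifold whose tangent bundle is a direct sum of holomorphic subbundles. We prove that an extremal K\"ahler metric on $X$ is locally a product along these subbundles if and only if its K\"ahler class contains a closed real $(1,1)$-form, of arbitrary signature, for which they are mutually orthogonal. This extends the splitting theorem of V.~Apostolov and H.~Huang~\cite{AH}, and its later unconditional form~\cite{ST}, from products of polarized manifolds to all holomorphic splittings and all K\"ahler classes. The main step, based on work of X.~X.~Chen and J.~Cheng~\cite{CC1,CC2}, is an analogue on the universal cover of E.~Calabi's maximal symmetry theorem. We deduce that an extremal metric has the smallest holonomy group in its K\"ahler class.
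\end{abstract}

\maketitle

\section{Introduction}
Throughout, $X$ is a compact connected K\"ahler manifold of complex dimension $n$, $\tX$ is its universal cover, and K\"ahler metrics are identified with their K\"ahler forms. Following E.~Calabi~\cite{cal}, a K\"ahler metric $\omega$ is {\it extremal} if the $(1,0)$-gradient of its scalar curvature $S_\omega$ is holomorphic. We use the same definition on non-compact manifolds. Metrics of constant scalar curvature (CSC), and among them K\"ahler--Einstein metrics, are the basic examples. By a theorem of R.~Berman and B.~Berndtsson~\cite{BB}, a K\"ahler class contains at most one extremal metric up to the identity component $\Aut_0(X)$ of the automorphism group.

V.~Apostolov and H.~Huang~\cite{AH} asked whether an extremal metric on a product of polarized manifolds must be a product metric. Their model was a theorem of S.-T.~Yau~\cite{yau}, refined by A.~Beauville~\cite{beauville}, which needs no global product: if the tangent bundle of a compact K\"ahler--Einstein manifold splits holomorphically, then its universal cover splits. We study extremal metrics in this wider setting.

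\begin{prob}\label{problem}
Let $TX=E_1\oplus\dots\oplus E_r$ be a decomposition into holomorphic subbundles of positive rank. When is an extremal K\"ahler metric on $X$ locally a Riemannian product with factors tangent to the $E_i$?
\end{prob}

Let us describe what is known.

\smallskip
First, suppose that $(X,L)=\prod_i(X_i,L_i)$ is a product of polarized manifolds and that the metric lies in $2\pi c_1(L)$. It is shown in \cite[Theorem~1]{AH} that the metric splits if the integral Futaki invariants of $(X,L)$ vanish, or if at most one of the groups $\Aut_0(X_i,L_i)$ has a centre of positive dimension. Both hypotheses were removed by the approximation theorems of T.~Mabuchi~\cite{mabuchi}, R.~Seyyedali~\cite{seyyedali} and Y.~Sano--C.~Tipler~\cite{ST}; the resulting statement is \cite[Corollary~1.5]{ST}. H.~Huang~\cite{huang} treated products of toric manifolds, and H.~Huang--L.~Sheng~\cite{HS} recently extended this to toric generalized K\"ahler structures. H.~Auvray~\cite{auvray} proved a splitting theorem for metrics of Poincar\'e type on a product with a punctured disc. All of these results start from a global product.

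\smallskip
Second, the summands in Problem~\ref{problem} need not be integrable, and when they are, their leaves may be dense. There are then no compact factors on which to test stability or to construct balanced metrics. Local splitting is known in special geometries, for instance for CSC metrics on projective bundles over a curve~\cite{ACGT}. On the complex analytic side, Beauville conjectured that an integrable splitting comes from a product decomposition of $\tX$. A proof for two summands is given in a recent preprint of OpenAI~\cite{OAI}. This decomposition is in general not isometric for any K\"ahler metric on $X$ (see Remark~\ref{r:sharp}).

\smallskip
Third, there is an obstruction in cohomology. Call a smooth closed real $(1,1)$-form $\alpha$ {\it split} if $\alpha(E_i,E_j)=0$ for all $i\neq j$. We require neither positivity nor non-degeneracy, so the classes of split forms make up a linear subspace of $H^{1,1}(X,\R)$. The class of a local product metric lies in this subspace.

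\smallskip
Our main result is that there is no other obstruction.

\begin{thm}\label{main}
Let $X$ be a compact K\"ahler manifold, $TX=E_1\oplus\dots\oplus E_r$ a decomposition into holomorphic subbundles, and $\omega$ an extremal K\"ahler metric on $X$. The following are equivalent.
\begin{enumerate}
\item[\rm (i)] The class $[\omega]$ contains a split form.
\item[\rm (ii)] $(\tX,\omega)$ is holomorphically isometric to a product $\prod_{i=1}^r(M_i,\omega_i)$ of complete extremal K\"ahler manifolds, in such a way that $E_i$ lifts to $TM_i$.
\end{enumerate}
\end{thm}

The manifold need not be projective, the class need not be rational, and nothing is assumed about automorphisms or about integrability of the $E_i$. The simplest case already contains \cite[Theorem~1]{AH} and \cite[Corollary~1.5]{ST}.

\begin{cor}\label{c:product}
Let $\Omega_i$ be K\"ahler classes on compact K\"ahler manifolds $X_i$. Every extremal metric on $\prod_iX_i$ in the class $\sum_i\Omega_i$ is a product of extremal metrics in the classes $\Omega_i$.
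\end{cor}

Calabi~\cite{cal-2} showed that an extremal metric has the largest possible connected isometry group. We derive Theorem~\ref{main} from the following version of this principle, which concerns symmetries of $\tX$ that need not descend to $X$ or to any finite cover of it.

\begin{thm}\label{hidden}
Let $\omega$ be an extremal K\"ahler metric on $X$, and let $\alpha$ be any smooth closed real $2$-form in the de Rham class $[\omega]$. Let $G$ be the group of all biholomorphisms of $\tX$ preserving the lift of $\alpha$. Then there is $a\in\Aut_0(X)$ such that the lift of $a^*\omega$ is $G$-invariant.
\end{thm}

The two theorems have the following further consequences.

\begin{cor}\label{c:holonomy}
Let $\omega$ be an extremal metric on $X$ and $\kappa$ any K\"ahler metric in $[\omega]$. Then the full holonomy group of $\omega$ is conjugate in ${\rm U}(n)$ to a subgroup of the holonomy group of $\kappa$.
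\end{cor}

\begin{cor}\label{c:cover}
If two compact K\"ahler manifolds $(X,\kappa)$ and $(X',\kappa')$ have holomorphically isometric universal covers, then $[\kappa]$ contains an extremal metric if and only if $[\kappa']$ does.

In particular, let $(B,\kappa_B)$ and $(Z,\kappa_Z)$ be compact K\"ahler manifolds, and let $\pi_1(B)$ act on $Z$ by holomorphic isometries. The class $[\kappa_B+\kappa_Z]$ on the flat bundle $(\widetilde B\times Z)/\pi_1(B)$ contains an extremal metric if and only if both $[\kappa_B]$ and $[\kappa_Z]$ do.
\end{cor}

The proof is organized as follows. Section~\ref{s:review} collects the results on extremal metrics that we use. In Section~\ref{s:average} we show that $G$ is locally compact and contains $\pi_1(X)$ as a cocompact lattice, so that tensors on $X$ can be averaged over $G$. Averaging does not preserve the extremal equation. It does, however, produce a $G$-invariant extremal vector field, and it shows that invariance persists along the continuity path of X.~X.~Chen~\cite{chen}. This gives Theorem~\ref{hidden}; the path plays the part that \cite{AH} proposed for the Calabi flow. In Section~\ref{s:cover} we show, for $r=2$, that a split form in a K\"ahler class forces $\tX=M_1\times M_2$. Finally, in Section~\ref{s:proof} we apply Theorem~\ref{hidden} to $X\times X$. Its universal cover has an involution exchanging the two copies of $M_2$, and invariance under this involution forces the metric to split.

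\section{The extremal vector field and the twisted extremal equation}\label{s:review}
The material of this section is known; general references are \cite{gauduchon,szekelyhidi}. We write $\omega=\sqrt{-1}\,g_{j\bar k}dz^j\wedge d\bar z^k$, $\Delta_\omega=g^{j\bar k}\partial_j\partial_{\bar k}$ and $S_\omega=\tr_\omega\Ric(\omega)$. Fix a K\"ahler class $\Omega$, and let $\bar S$ be the mean scalar curvature of its metrics.

Let $\fh$ be the Lie algebra of holomorphic $(1,0)$-vector fields $\xi$ such that $\iota_\xi\omega=\sqrt{-1}\,\bar\partial\theta_\xi^\omega$ for some complex function $\theta^\omega_\xi$. We call $\theta^\omega_\xi$ the potential of $\xi$ and normalize it by $\int_X\theta^\omega_\xi\,\omega^n=0$. The algebra $\fh$ does not depend on $\omega$. Replacing $\omega$ by $\omega+\ddb\varphi$ replaces $\theta^\omega_\xi$ by $\theta^\omega_\xi+\xi(\varphi)$. The Futaki invariant and the complex bilinear form of A.~Futaki and T.~Mabuchi~\cite{FM},
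$$
\Fut(\xi)=\int_X\theta^\omega_\xi S_\omega\,\omega^n,\qquad
\langle\xi,\eta\rangle=\int_X\theta^\omega_\xi\theta^\omega_\eta\,\omega^n,
$$
are independent of $\omega\in\Omega$. (For the latter, the variation of $\langle\xi,\xi\rangle$ in the direction $\psi$ is $\int_X(2\theta_\xi\,\xi(\psi)+\theta_\xi^2\Delta\psi)\,\omega^n=0$.) In particular, they are $\Aut_0(X)$-invariant.

Suppose from now on that $\omega\in\Omega$ is extremal. Its {\it extremal vector field} is the element $\zeta\in\fh$ with potential $S_\omega-\bar S$. Thus
\begin{equation}\label{e:fut}
\Fut(\xi)=\langle\zeta,\xi\rangle\qquad\mbox{for all }\xi\in\fh.
\end{equation}

\begin{thm}[E.~Calabi \cite{cal-2}]\label{t:calabi}
The algebra $\fh$ is the direct sum of the eigenspaces $\fh_\lambda$ of $\ad\zeta$. The non-zero eigenvalues are real and all have the same sign. The space $\fh_0$ is the complexification of the space of fields in $\fh$ whose potential with respect to $\omega$ is real.
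\end{thm}

\begin{lemma}\label{l:conjugate}
If $\zeta'\in\fh$ satisfies $\Fut=\langle\zeta',\cdot\rangle$, then $\zeta'$ is the extremal vector field of $a^*\omega$ for some $a\in\Aut_0(X)$.
\end{lemma}

\begin{proof}
Invariance of the bilinear form gives $(\lambda+\mu)\langle\fh_\lambda,\fh_\mu\rangle=0$. On $\fh_0$ the form is the complexification of a positive definite one. Its kernel is therefore $\fn=\bigoplus_{\lambda\ne0}\fh_\lambda$, and $\zeta'\in\zeta+\fn$ by \eqref{e:fut}.

Let $\eta\in\fh_\lambda$ be the non-zero component of $\zeta'-\zeta$ with $|\lambda|$ smallest. Since $[\eta,\zeta]=-\lambda\eta$ and $[\fh_\lambda,\fh_\mu]\subset\fh_{\lambda+\mu}$, we have
$$e^{\ad(\eta/\lambda)}\zeta'\in\zeta+\bigoplus_{|\mu|>|\lambda|}\fh_\mu .$$
The map $e^{\ad(\eta/\lambda)}$ is induced by an element of $\Aut_0(X)$. After finitely many such steps we obtain $\zeta'=a^*\zeta$ with $a\in\Aut_0(X)$.
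\end{proof}

The imaginary part of $\zeta$ is a Killing field of $\omega$. Let $T$ be the closure of its flow, a compact torus which may be trivial. Fix a $T$-invariant K\"ahler form $\chi\in\Omega$, and let $\cH^T$ be the set of smooth real $T$-invariant functions $\varphi$ with $\omega_\varphi=\chi+\ddb\varphi>0$. Quantities attached to $\omega_\varphi$ carry the subscript $\varphi$. In particular $\theta_\varphi=\theta_0+\zeta(\varphi)$ is the potential of $\zeta$. It is real, because $\zeta$ maps real $T$-invariant functions to real functions. Its extrema are attained at zeros of $\zeta$, so
\begin{equation}\label{e:theta}
\sup_X|\theta_\varphi|\le\sup_X|\theta_0|.
\end{equation}
For $t\ge0$ we consider the {\it twisted extremal equation}
\begin{equation}\label{e:path}
S_\varphi-\bar S-\theta_\varphi=t\,(\tr_\varphi\chi-n),\qquad\varphi\in\cH^T.
\end{equation}
Up to a change of parameter this is Chen's path~\cite{chen}, as adapted to extremal metrics by W.~He~\cite{he}. Its solutions for $t=0$ are extremal, and one of them is a potential $\varphi_*$ of $\omega$. Equation~\eqref{e:path} describes the critical points of $\cM+t\cJ$, where the relative Mabuchi energy $\cM$ and the functional $\cJ$ vanish at $0$ and satisfy
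\begin{align*}
d\cM_\varphi(\psi)&=-\int_X\psi\,(S_\varphi-\bar S-\theta_\varphi)\,\omega_\varphi^n,\\
d\cJ_\varphi(\psi)&=\int_X\psi\,(\tr_\varphi\chi-n)\,\omega_\varphi^n.
\end{align*}
Both are unchanged when a constant is added to $\varphi$. The functional $\cJ$ is Aubin's $I-J$, so that
\begin{equation}\label{e:aubin}
0\le\int_X\varphi\,(\chi^n-\omega_\varphi^n)\le(n+1)\cJ(\varphi).
\end{equation}
We also put $F_\varphi=\log(\omega_\varphi^n/\chi^n)$ and $\Ent(\varphi)=\int_XF_\varphi\,\omega_\varphi^n$.

We rely on the following two theorems.

\begin{thm}[R.~Berman--B.~Berndtsson \cite{BB}]\label{t:BB}
{\rm (a)} Any two extremal metrics in $\Omega$ differ by an element of $\Aut_0(X)$.

{\rm (b)} For $t\ge0$, any solution of \eqref{e:path} minimizes $\cM+t\cJ$ on $\cH^T$.
\end{thm}

Part (b) is the consequence of the convexity of $\cM$ and $\cJ$ along weak geodesics proved in \cite[\S\S3--4]{BB}. The combined twisted and relative statement is recorded in \cite[\S4]{DS}; see also \cite{he}.

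\begin{thm}[X.~X.~Chen--J.~Cheng \cite{CC1,CC2}]\label{t:CC}
Let $\omega_\varphi=\chi+\ddb\varphi$ be a smooth K\"ahler metric with $\Delta_\varphi F_\varphi=f+\tr_\varphi\eta$, where $f$ is a smooth function and $\eta$ a smooth real $(1,1)$-form. Then $C^{-1}\chi\le\omega_\varphi\le C\chi$, where $C$ depends only on $(X,\chi)$ and on upper bounds for $\Ent(\varphi)$, $\sup|f|$ and $\sup|\eta|_\chi$.
\end{thm}

This is the formulation of \cite[Theorem~3.2]{he}. The two theorems give estimates for \eqref{e:path} down to $t=0$, with no correction by automorphisms. The comparison with $\varphi_*$ below is the one used in \cite{CC2} for the regularity of minimizers.

\begin{lemma}\label{l:compact}
For each $t_0>0$, the solutions of \eqref{e:path} with $0<t\le t_0$, normalized by $\sup_X\varphi=0$, are bounded in every $\cC^k$ and satisfy $\omega_\varphi\ge C^{-1}\chi$ with a uniform constant $C$.
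\end{lemma}

\begin{proof}
Applying Theorem~\ref{t:BB}(b) to $\varphi$ and then to $\varphi_*$, we get
$$\cM(\varphi)+t\cJ(\varphi)\le\cM(\varphi_*)+t\cJ(\varphi_*)\le\cM(\varphi)+t\cJ(\varphi_*).$$
Hence $\cJ(\varphi)\le\cJ(\varphi_*)$ and $\cM(\varphi)\le\cM(\varphi_*)+t_0\cJ(\varphi_*)$. The normalization bounds $\int_X(-\varphi)\chi^n$, so \eqref{e:aubin} bounds $\int_X(-\varphi)\omega_\varphi^n$.

Since $S_\varphi=-\Delta_\varphi F_\varphi+\tr_\varphi\Ric(\chi)$, the differential of $\cM-\Ent$ is
$$\psi\mapsto\int_X\psi\,\big(\bar S+\theta_\varphi-\tr_\varphi\Ric(\chi)\big)\,\omega_\varphi^n.$$
Integrate this along $\tau\varphi$, $0\le\tau\le1$. By \eqref{e:theta}, and because $\int_X(-\varphi)\,\omega_\varphi^j\wedge\chi^{n-j}$ is non-decreasing in $j$, we find $|\cM(\varphi)-\Ent(\varphi)|\le C\int_X(-\varphi)\omega_\varphi^n$. Thus $\Ent(\varphi)$ is bounded above.

Now \eqref{e:path} is equivalent to the system
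\begin{equation}\label{e:system}
\omega_\varphi^n=e^{F_\varphi}\chi^n,\qquad
\Delta_\varphi F_\varphi=tn-\bar S-\theta_\varphi+\tr_\varphi(\Ric(\chi)-t\chi).
\end{equation}
Theorem~\ref{t:CC} and \eqref{e:theta} give $C^{-1}\chi\le\omega_\varphi\le C\chi$. The second equation is then uniformly elliptic, with bounded solution and bounded right-hand side. By the Krylov--Safonov estimate $F_\varphi$ is bounded in a H\"older space. The first equation then bounds $\varphi$ in $\cC^{2,\gamma}$ for some $\gamma>0$, by \cite{wang}. Schauder estimates applied alternately to the two equations give all higher bounds.
\end{proof}

We finally compute the linearization, as in \cite{chen,hashimoto,he}. Let $\varphi$ solve \eqref{e:path} with $t>0$, and use $\omega_\varphi$ to raise indices and take covariant derivatives. Put $\cD=\bar\partial\nabla^{1,0}$. In the direction of a real $T$-invariant function $\psi$, the variations of $S_\varphi$, $\theta_\varphi$ and $\tr_\varphi\chi$ are respectively
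$$-\cD^*\cD\psi+g^{j\bar k}(S_\varphi)_j\psi_{\bar k},\qquad
\zeta(\psi)=g^{j\bar k}(\theta_\varphi)_j\psi_{\bar k},\qquad
-\chi^{j\bar k}\psi_{j\bar k}.$$
As $\chi$ is closed, $\nabla_j\chi^{j\bar k}=g^{j\bar k}(\tr_\varphi\chi)_j$. Using the equation, we see that the difference of the two sides of \eqref{e:path} has variation
\begin{equation}\label{e:L}
L\psi=-\cD^*\cD\psi+t\,\nabla_j(\chi^{j\bar k}\psi_{\bar k}).
\end{equation}
This formula defines a self-adjoint elliptic operator on all complex functions. Its kernel consists of the constants, since
$$\int_X\bar\psi\,L\psi\;\omega_\varphi^n=-\int_X\big(|\cD\psi|^2+t\,|\nabla^{1,0}\psi|_\chi^2\big)\,\omega_\varphi^n .$$

\section{The averaging operator $\A$}\label{s:average}
In this section we prove Theorem~\ref{hidden}. Let $\alpha$ be a closed real $2$-form representing a K\"ahler class $\Omega$, and measure lengths with a fixed K\"ahler metric $\omega\in\Omega$. Tensors on $X$ are identified with tensors on $\tX$ that are invariant under the deck group $\Gamma$.

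Although $\alpha$ may be degenerate or indefinite, it controls holomorphic discs. The proof combines R.~Brody's reparametrization~\cite{brody} with the length--area argument familiar from K\"ahler hyperbolicity~\cite{gromov}.

\begin{lemma}\label{l:brody}
For every $C_0$ there is $C$ with the following property. If $0<\varepsilon\le1$ and $h:\{|z|<\varepsilon\}\to X$ is a holomorphic disc with $|h^*\alpha|\le C_0$ in the Euclidean norm, then $|dh(0)|\le C/\varepsilon$.
\end{lemma}

\begin{proof}
By rescaling we may take $\varepsilon=1$. Suppose that $|h_k^*\alpha|\le C_0$ and $|dh_k(0)|\to\infty$. By Brody's lemma there are, along a subsequence, points $z_k$ and numbers $\rho_k\to0$ such that $h_k(z_k+\rho_kz)$ converges locally uniformly to a non-constant holomorphic map $h:\C\to X$. The rescaled maps pull $\alpha$ back to forms of norm at most $C_0\rho_k^2$, so $h^*\alpha=0$.

Write $\omega=\alpha+d\beta$ on $X$, and let $A(R)=\int_{|z|<R}h^*\omega>0$. Since $\beta$ is bounded, Stokes' theorem and the Cauchy--Schwarz inequality give
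$$A(R)^2=\Big(\int_{|z|=R}h^*\beta\Big)^2\le C'R\,A'(R).$$
Integrating, we get $1/A(1)\ge(\log R)/C'$ for all $R>1$, which is absurd.
\end{proof}

Let $G\supset\Gamma$ be the group of biholomorphisms of $\tX$ preserving $\alpha$, with the compact-open topology. For isometry groups the next statement is classical, and it is the starting point of \cite{FW}.

\begin{lemma}\label{l:lattice}
The group $G$ is locally compact, and $\Gamma$ is a discrete cocompact subgroup of $G$.
\end{lemma}

\begin{proof}
As $X$ is compact, there is $c>0$ such that for every unit vector $v\in T\tX$ there is a holomorphic map $j$ from the unit disc to $\tX$ with $j'(0)=cv$ and $|dj|\le1$. For $f\in G$, the form $(f\circ j)^*\alpha=j^*\alpha$ is uniformly bounded. Lemma~\ref{l:brody}, applied to the projection of $f\circ j$ to $X$, bounds $|df(v)|$. So the elements of $G$, and hence their inverses, have a common Lipschitz constant.

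Fix $p\in\tX$. By the Arzel\`a--Ascoli theorem applied to $f$ and $f^{-1}$, and by Cauchy's estimates, the set $G_K=\{f\in G: f(p)\in K\}$ is compact for every compact $K\subset\tX$. If $K$ is a neighbourhood of $p$ with $\Gamma K=\tX$, then $G_K$ is a neighbourhood of the identity, $\Gamma\cap G_K$ is finite, and $G=\Gamma G_K$.
\end{proof}

A discrete cocompact subgroup is a lattice \cite[Chapter~I]{raghunathan}, so $\Gamma\backslash G$ carries a probability measure $\nu$ invariant under right translations.

\begin{defn}
For a tensor field $\tau$ on $X$, we put
$$\A\tau=\int_{\Gamma\backslash G}f^*\tau\;d\nu(\Gamma f).$$
\end{defn}

The integrand is well defined because $\tau$ is $\Gamma$-invariant. The tensor $\A\tau$ is $G$-invariant, so it is again a tensor on $X$, and $\A\tau=\tau$ exactly when $\tau$ is $G$-invariant. Since $f$ can be taken in a compact set of biholomorphisms, $\A$ preserves smoothness and H\"older regularity, and we may differentiate under the integral. Hence $\A$ commutes with every $G$-invariant linear differential operator, in particular with $d$ and $\bar\partial$.

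It follows that $\A\omega=\alpha+d\A\beta$ is a $G$-invariant K\"ahler metric in $\Omega$, where again $\omega=\alpha+d\beta$. Moreover, for every $G$-invariant volume form $\mu$ and all continuous functions $u,v$ on $X$,
\begin{equation}\label{e:symmetric}
\int_X(\A u)\,\mu=\int_Xu\,\mu,\qquad\int_X(\A u)\,v\,\mu=\int_Xu\,(\A v)\,\mu.
\end{equation}
Indeed, we may assume $u$ smooth and write $u\mu=c\mu+d\eta$ on $X$ with $c$ constant. Then $(\A u)\mu=c\mu+d\A\eta$, which gives the first identity. By that identity, both sides of the second are equal to $\int_X(\A u)(\A v)\,\mu$.

\begin{prop}\label{p:field}
If $\Omega$ contains an extremal metric, then it contains one whose extremal vector field is $G$-invariant.
\end{prop}

\begin{proof}
Let $\zeta$ be the extremal vector field of some extremal metric in $\Omega$. We compute potentials with respect to a $G$-invariant K\"ahler metric $\kappa\in\Omega$. For $\xi\in\fh$, the field $\A\xi$ is holomorphic. Averaging $\iota_\xi\kappa=\sqrt{-1}\,\bar\partial\theta^\kappa_\xi$ shows that
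\begin{equation}\label{e:potential}
\A\xi\in\fh,\qquad\theta^\kappa_{\A\xi}=\A\theta^\kappa_\xi.
\end{equation}
By \eqref{e:symmetric}, the operator $\A$ is symmetric for $\langle\cdot,\cdot\rangle$, and $\Fut\circ\A=\Fut$ because $S_\kappa$ is $G$-invariant. With \eqref{e:fut} this gives
$$\langle\A\zeta,\xi\rangle=\langle\zeta,\A\xi\rangle=\Fut(\A\xi)=\Fut(\xi)$$
for all $\xi\in\fh$. Now apply Lemma~\ref{l:conjugate} to $\zeta'=\A\zeta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{hidden}]
By Theorem~\ref{t:BB}(a) it is enough to find one $G$-invariant extremal metric in $\Omega=[\omega]$. By Proposition~\ref{p:field} we may assume that the extremal vector field $\zeta$ of $\omega$ is $G$-invariant. Then $\A$ commutes with the Lie derivative along ${\rm Im}\,\zeta$, so it preserves $T$-invariance. Call a tensor {\it invariant} if it is invariant under both $T$ and $G$.

We first choose $\chi$ so that \eqref{e:path} has an explicit solution (compare \cite{hashimoto}). The metric $\kappa=\A\omega$ is invariant. So is the real function $\theta_\zeta^\kappa$, by \eqref{e:potential}. Let $u$ be the solution of
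$$\Delta_\kappa u=S_\kappa-\bar S-\theta^\kappa_\zeta,\qquad\int_Xu\,\kappa^n=0.$$
The function $\A u$ and the $T$-translates of $u$ solve the same problem, so $u$ is invariant. For $t_0$ large, $\chi=\kappa+t_0^{-1}\ddb u$ is an invariant K\"ahler form in $\Omega$, and $t_0(\tr_\kappa\chi-n)=\Delta_\kappa u$. With this $\chi$, the potential $\varphi=-u/t_0$ of $\kappa$ solves \eqref{e:path} for $t=t_0$.

Let $I$ be the set of $t\in(0,t_0]$ for which \eqref{e:path} has a smooth invariant solution. It contains $t_0$, and it is closed in $(0,t_0]$ by Lemma~\ref{l:compact}. To prove that it is open, let $\cC^{k,\gamma}_{\rm inv}$ be the closed subspace of real invariant functions in $\cC^{k,\gamma}(X,\C)$, and put
$$\Psi(t,\varphi)=S_\varphi-\bar S-\theta_\varphi-t\,(\tr_\varphi\chi-n)+\int_X\varphi\,\chi^n .$$
Since $\chi$, $\zeta$ and $\theta_0$ are invariant, $\Psi$ is a smooth map from an open subset of $\R\times\cC^{4,\gamma}_{\rm inv}$ to $\cC^{0,\gamma}_{\rm inv}$. Integration against $\omega_\varphi^n$ shows that its zeros are the invariant solutions of \eqref{e:path} with $\int_X\varphi\,\chi^n=0$. They are smooth, by elliptic regularity for \eqref{e:system}.

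At a zero with $t>0$, the derivative of $\Psi$ in $\varphi$ is the restriction of
$$\widehat L:\cC^{4,\gamma}(X,\C)\to\cC^{0,\gamma}(X,\C),\qquad\widehat L\psi=L\psi+\int_X\psi\,\chi^n,$$
with $L$ as in \eqref{e:L}. The kernel of $L$ consists of the constants and its image of the functions of $\omega_\varphi^n$-mean zero, so $\widehat L$ is an isomorphism. Suppose that $\widehat L\psi=v$ is real and invariant. As $\widehat L$ commutes with $T$, the function $\psi$ is $T$-invariant. It is real, because $\widehat L$ maps real $T$-invariant functions to real functions. Finally $L$ is a $G$-invariant differential operator, so \eqref{e:symmetric} gives $\widehat L\A\psi=\A v=v$, and hence $\A\psi=\psi$. Thus $\widehat L:\cC^{4,\gamma}_{\rm inv}\to\cC^{0,\gamma}_{\rm inv}$ is an isomorphism, and $I$ is open by the implicit function theorem.

Therefore $I=(0,t_0]$. By Lemma~\ref{l:compact}, some sequence of invariant solutions with $t\to0$ converges smoothly to an invariant solution for $t=0$. This is the required extremal metric.
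\end{proof}

\section{Split forms and the universal cover}\label{s:cover}
In this section $TX=E_1\oplus E_2$, and $\alpha$ is a split form representing a K\"ahler class. No extremal metric is involved.

\begin{lemma}\label{l:integrable}
The subbundles $E_1$ and $E_2$ are integrable.
\end{lemma}

\begin{proof}
Let $u,v$ be local holomorphic sections of $E_1$ and $w$ one of $E_2$, all viewed as $(1,0)$-fields. As $\alpha$ is split and of type $(1,1)$, we have $0=d\alpha(u,v,\bar w)=-\alpha([u,v],\bar w)$. Since $\int_X\alpha^n>0$, the form $\alpha$ is non-degenerate on a non-empty open set, and on that set $[u,v]\in E_1$. So the holomorphic bundle map $\Lambda^2E_1\to TX/E_1$ induced by the bracket vanishes on an open set, hence everywhere. The same argument applies to $E_2$.
\end{proof}

\begin{prop}\label{p:cover}
There is a biholomorphism $\tX\cong M_1\times M_2$ under which $E_i$ lifts to $TM_i$.
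\end{prop}

Given Lemma~\ref{l:integrable}, this is a special case of the main theorem of the preprint \cite{OAI}. We include a proof so that our results do not depend on it. Its main device appears in \cite{OAI}: a local product map is continued across a convex boundary whose complex tangent space is oblique to the two factors, using that the projections $P_i:TX\to E_i$ are bounded. In our situation Lemma~\ref{l:brody} replaces the area estimates and the meromorphic extension theorem needed there.

By the Frobenius theorem, $X$ is covered by {\it product charts} $U_1\times U_2$, where the $U_i$ are balls and $TU_i=E_i$. Let $N_1,N_2$ be connected complex manifolds. A holomorphic map $\Phi$ from an open subset of $N_1\times N_2$ to $X$ is {\it adapted} if $d\Phi(TN_i)\subset E_i$ for $i=1,2$. In a product chart such a map is locally of the form $(h_1(z),h_2(w))$. Hence an adapted map on a connected domain is determined by its restrictions to the two slices through any one point. A holomorphic extension of an adapted map to a connected domain is again adapted.

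\begin{lemma}\label{l:extension}
Let $N_1,N_2$ be simply connected, and let $f_i:N_i\to X$ be holomorphic maps tangent to $E_i$ with $f_1(z_0)=f_2(w_0)$. Then there is an adapted map $\Phi:N_1\times N_2\to X$ with $\Phi(\cdot,w_0)=f_1$ and $\Phi(z_0,\cdot)=f_2$.
\end{lemma}

\begin{proof}
Suppose first that $N_1,N_2$ are unit balls. By homogeneity we may take $z_0=0$ and $w_0=0$. Fix an integer $m\ge1$, put $\rho(z,w)=|z|^{2m}+|w|^{2m}$, and consider the convex domains $D_R=\{\rho<R\}$. The domains $D_1$ exhaust $N_1\times N_2$ as $m\to\infty$, so it suffices to construct $\Phi$ on $D_1$. A product chart gives $\Phi$ on $D_R$ for small $R$. Let $R\le1$ be maximal with this property, and suppose that $R<1$. We show that $\Phi$ extends near each point $p=(z_1,w_1)\in\partial D_R$.

{\it Case 1: $w_1=0$.} (The case $z_1=0$ is symmetric.) In a product chart around $f_1(z_1)$, write $f_1(z)=(h_1(z),y_0)$ for $z$ in a small ball $W_1$ about $z_1$. Choose $z'\in W_1$ with $|z'|<|z_1|$. For $w$ in a small ball $W_2$ about $0$ we have $\Phi(z',w)=(h_1(z'),h_2(w))$. The adapted map $(h_1(z),h_2(w))$ on $W_1\times W_2$ has the same slices through $(z',0)$ as $\Phi$. So it agrees with $\Phi$ on the convex set $(W_1\times W_2)\cap D_R$.

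{\it Case 2: $z_1\ne0$ and $w_1\neq0$.} The form $\Phi^*\alpha$ is closed and has no mixed terms. The slices of $D_R$ are connected and meet the axes, so $\Phi^*\alpha=f_1^*\alpha+f_2^*\alpha$. As $R<1$, this form is bounded on $D_R$.

Let $q\in D_R$ be near $p$, and put $\delta(q)=R-\rho(q)$. If $v$ is a unit vector with $\partial\rho_q(v)=0$, Taylor's formula shows that the disc $q+\tau v$, $|\tau|<c\,\delta(q)^{1/2}$, lies in $D_R$, with $c>0$ uniform. By Lemma~\ref{l:brody},
$$|d\Phi_q(v)|\le C\delta(q)^{-1/2}|v|\qquad\mbox{for }v\in\ker\partial\rho_q.$$
Both $\partial_z\rho$ and $\partial_w\rho$ are non-zero at $p$. So for each $v_1\in TN_1$ there is $v_2\in TN_2$ with $v_1+v_2\in\ker\partial\rho_q$ and $|v_2|\le C|v_1|$. Since $d\Phi(v_1)=P_1d\Phi(v_1+v_2)$, and likewise with the factors exchanged, we obtain $|d\Phi|\le C\delta^{-1/2}$ near $p$.

Let $q,q'\in D_R$ be within distance $\varepsilon$ of $p$. Join them by the polygonal path with vertices $q$, $(1-\varepsilon)q$, $(1-\varepsilon)q'$, $q'$. We have $\delta((1-s)q)\ge Rs$, and likewise for $q'$, while $\delta\ge R\varepsilon$ on the middle segment by convexity. The image of the path therefore has length at most $C\sqrt\varepsilon$, so $\Phi$ has a limit at $p$.

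Consequently $p$ has a convex neighbourhood $W$ such that $\Phi(W\cap D_R)$ lies in a product chart. There $\Phi=(h_1(z),h_2(w))$, where $h_1$ and $h_2$ are holomorphic on the two projections of the convex open set $W\cap D_R$. These projections contain $z_1$ and $w_1$, because $(z_1,(1-s)w_1)$ and $((1-s)z_1,w_1)$ lie in $W\cap D_R$ for small $s>0$. The same formula thus extends $\Phi$ to a neighbourhood of $p$.

\smallskip
We now have extensions to small balls centred at the points of $\partial D_R$. If two such balls meet, their intersection is connected and, by convexity, meets $D_R$. So the extensions glue to an adapted map near $\overline D_R$, contradicting the maximality of $R$. This proves the lemma for two balls.

Next suppose that, for a given $N_1$, the lemma holds whenever $N_2$ is a ball, and let $N_2$ be any simply connected manifold. For $V\subset N_2$ open, let ${\mathcal S}(V)$ be the set of adapted maps $\Phi:N_1\times V\to X$ with $\Phi(z_0,\cdot)=f_2$. If $V$ is a coordinate ball and $w\in V$, then $\Phi\mapsto\Phi(\cdot,w)$ is a bijection from ${\mathcal S}(V)$ onto the set of holomorphic maps $N_1\to X$ which are tangent to $E_1$ and send $z_0$ to $f_2(w)$. So the sheaf ${\mathcal S}$ is locally constant, hence constant, and the lemma holds for $(N_1,N_2)$. Using this first with $N_1$ a ball, and then with the two factors exchanged, gives the general case.
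\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:cover}]
Let $f_1:(M_1,z_0)\to X$ and $f_2:(M_2,w_0)\to X$ be the universal covers of the leaves of $E_1$ and $E_2$ through a point. Let $\Phi:M_1\times M_2\to X$ be given by Lemma~\ref{l:extension}.

We claim that each slice $\Phi(\cdot,w)$ is the universal cover of a leaf. Let $f_1':(M_1',z_0')\to X$ be the universal cover of the $E_1$-leaf through $f_2(w)$. Let $\Phi'$ be the adapted map on $M_1'\times M_2$ with $\Phi'(\cdot,w)=f_1'$ and $\Phi'(z_0',\cdot)=f_2$. There are pointed lifts $a:M_1\to M_1'$ of $\Phi(\cdot,w)$ and $b:M_1'\to M_1$ of $\Phi'(\cdot,w_0)$. Comparing slices gives $\Phi=\Phi'\circ(a\times\id)$ and $\Phi'=\Phi\circ(b\times\id)$. Hence $f_1\circ b\circ a=f_1$ and $f_1'\circ a\circ b=f_1'$, so $a$ and $b$ are mutually inverse. This proves the claim, and the same holds for the slices $\Phi(z,\cdot)$. In particular $\Phi$ is a local biholomorphism.

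Let $U=U_1\times U_2$ be a product chart and $(z,w)\in\Phi^{-1}(U)$. By the claim, the two plaques through $\Phi(z,w)$ lift to maps $s_i:U_i\to M_i$ passing through $z$ and $w$. The adapted map $\Phi\circ(s_1\times s_2)$ is the identity on these plaques, hence on $U$. So every point of $\Phi^{-1}(U)$ lies on a section of $\Phi$ over $U$. Therefore $\Phi$ is a covering map, and its source is simply connected.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{s:proof}
We begin with a lemma which removes the automorphism appearing in Theorem~\ref{hidden}.

\begin{lemma}\label{l:aut}
If $TX=E_1\oplus E_2$ admits a split K\"ahler form, then $\Aut_0(X)$ preserves $E_1$ and $E_2$.
\end{lemma}

\begin{proof}
Let $\kappa=\kappa_1+\kappa_2$ be such a form, and let $n_i$ be the rank of $E_i$. In a product chart with coordinates $(x,y)$, the equation $d\kappa=0$ says that $\kappa_1$ and $\kappa_2$ are closed and depend only on $x$ and on $y$ respectively. Let $\xi=\xi_1+\xi_2$ be a holomorphic vector field on $X$, with $\xi_i\in E_i$. Only derivatives in $y$ contribute to the exact form
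$$\ddb|\xi_1|_\kappa^2\wedge\kappa_1^{n_1}\wedge\kappa_2^{n_2-1},$$
which is therefore a positive constant multiple of $|\partial_y\xi_1|^2\kappa^n$. By Stokes' theorem, $\xi_1$ is independent of $y$. Likewise $\xi_2$ is independent of $x$. So the flow of $\xi$ preserves both subbundles.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
If (ii) holds, then $\omega$ is itself split. Conversely, let $\alpha\in[\omega]$ be split, and suppose first that $r=2$. By Proposition~\ref{p:cover}, $\tX=M_1\times M_2$. Being closed and split, $\alpha$ is the sum of two forms pulled back from $M_1$ and $M_2$.

For forms $\eta,\eta'$ on $X$, write $\eta\boxplus\eta'={\rm pr}_1^*\eta+{\rm pr}_2^*\eta'$ on $X\times X$. The metric $\omega\boxplus\omega$ is extremal, and its class contains $\alpha\boxplus\alpha$. On the universal cover $M_1\times M_2\times M_1\times M_2$, the form $\alpha\boxplus\alpha$ is preserved by the biholomorphism
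$$\sigma(x,y,x',y')=(x,y',x',y).$$
By the K\"unneth formula for holomorphic vector fields, $\Aut_0(X\times X)=\Aut_0(X)\times\Aut_0(X)$. So Theorem~\ref{hidden} gives $a,b\in\Aut_0(X)$ such that $a^*\omega\boxplus b^*\omega$ is $\sigma$-invariant.

For this metric the $x$-directions are orthogonal to the $y'$-directions, since they belong to different copies of $X$. Applying $\sigma$, we see that the $x$-directions are orthogonal to the $y$-directions. Thus $a^*\omega$ is a split K\"ahler form, and by Lemma~\ref{l:aut} so is $\omega$. Being closed, $\omega$ lifts to a product metric on $M_1\times M_2$. In particular $E_1$ and $E_2$ are orthogonal and parallel.

For general $r$, apply this to each decomposition $TX=E_i\oplus\bigoplus_{j\ne i}E_j$. The $E_i$ are then parallel and mutually orthogonal, and de Rham's theorem gives $(\tX,\omega)=\prod_i(M_i,\omega_i)$ with complete K\"ahler factors tangent to the $E_i$. Finally, the $E_i$-component of the holomorphic field $\nabla^{1,0}S_\omega$ is $\nabla^{1,0}S_{\omega_i}$, so each $\omega_i$ is extremal.
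\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:product}]
The class $\sum_i\Omega_i$ contains a split form. By Theorem~\ref{main}, any extremal metric in it is a sum of pull-backs of extremal metrics on the $X_i$. Restriction to the factors identifies their classes.
\end{proof}

\begin{rem}
For a global product, $\sigma$ descends to an automorphism of $X\times X$, and Theorem~\ref{t:BB}(a) alone gives $\sigma^*(\omega\boxplus\omega)=a^*\omega\boxplus b^*\omega$. This already implies that $\omega$ is split. So Corollary~\ref{c:product} needs only the uniqueness theorem. Sections~\ref{s:average} and \ref{s:cover} serve to treat splittings which do not come from a product decomposition of $X$.
\end{rem}

\begin{proof}[Proof of Corollary~\ref{c:holonomy}]
Write $(\tX,\kappa)=\prod_{i=0}^k(M_i,\kappa_i)$, where $M_1,\dots,M_k$ are the irreducible de Rham factors whose holonomy is the full unitary group, and $M_0$ is the product of the other factors. By Berger's theorem \cite[Chapter~10]{besse}, each of these other factors is symmetric or Ricci-flat. So $\kappa_0$ has constant scalar curvature.

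The group $\Gamma$ preserves $TM_0$ and permutes $TM_1,\dots,TM_k$. All these subbundles therefore descend to a finite cover of $X$, on which $\kappa$ is split. Theorem~\ref{main} on this cover gives $\omega=\omega_0+\dots+\omega_k$, with $\omega_i$ an extremal metric on $M_i$. The metric
$$\omega'=\kappa_0+\omega_1+\dots+\omega_k$$
is $\Gamma$-invariant and extremal. Write $\omega-\kappa=\ddb\varphi$ on $X$, and let $P$ be the holomorphic projection onto $TM_0$, which is defined on $X$. Then
$$\omega-\omega'=\omega_0-\kappa_0=-\sqrt{-1}\,\bar\partial(\partial\varphi\circ P)$$
is closed and $\bar\partial$-exact, hence exact by the $\partial\bar\partial$-lemma. By Theorem~\ref{t:BB}(a), $\omega'$ is holomorphically isometric to $\omega$, so it suffices to treat $\omega'$.

Fix a point of $\tX$, and write the tangent space at its image $x\in X$ as $\bigoplus_iV_i$ accordingly. Choose a complex linear isometry $Q:(T_xX,\omega')\to(T_xX,\kappa)$ which preserves each $V_i$ and is the identity on $V_0$. Let $\tau'$ and $\tau$ be the parallel transports of $\omega'$ and $\kappa$ around a loop at $x$. They agree on $V_0$ and permute $V_1,\dots,V_k$ in the same way. So $\tau^{-1}Q\tau'Q^{-1}$ lies in $\{\id\}\times\prod_{i\ge1}{\rm U}(V_i)$, which is contained in the holonomy group of $\kappa$. Hence $Q\tau'Q^{-1}$ belongs to that holonomy group too.
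\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:cover}]
Identify the two universal covers. Their group $G$ of holomorphic isometries contains both deck groups. If $[\kappa]$ contains an extremal metric, then Theorem~\ref{hidden} with $\alpha=\kappa$ gives a $G$-invariant one, say $\kappa+\ddb\varphi$. It equals $\kappa+\ddb\A\varphi$, and $\A\varphi$ descends to $X'$. This gives an extremal metric in $[\kappa']$, and the converse is symmetric. For the second statement, compare the flat bundle with $B\times Z$ and use Corollary~\ref{c:product}.
\end{proof}

\begin{rem}\label{r:sharp}
Condition (i) of Theorem~\ref{main} implies that the components of $[\omega]$ in $H^{1,1}(X)=\bigoplus_iH^1(X,E_i^*)$ are real classes. This weaker condition is not sufficient, even for integrable $E_i$.

Indeed, let $X=P(V)$, where $V$ is a stable bundle of rank $2$ and degree $0$ over a curve $C$ of genus at least $2$, and let $\nabla$ be the flat unitary connection on $V$. For $\phi\in H^0(C,K_C\otimes{\rm End}_0V)$, the flat holomorphic connection $\nabla+\phi$ defines a splitting $TX=T_{X/C}\oplus H_\phi$. The first Chern classes of the two summands span $H^{1,1}(X,\R)$, and $c_1(E_i)\in H^1(X,E_i^*)$ by \cite{beauville}. So the weaker condition holds for every $\phi$ and every K\"ahler class. Each K\"ahler class contains a locally symmetric CSC metric, for which the orthogonal complement of $T_{X/C}$ is $H_0$. For $\phi\neq0$ this metric does not satisfy (ii). By Theorem~\ref{main}, no K\"ahler class then contains a split form.
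\end{rem}

\end{document}
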